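\documentclass[11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[margin=30mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title[Continuous extensions of Gowdy spacetimes]{Critical Velocity and
Continuous Extensions of Vacuum Gowdy Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
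We determine which smooth vacuum $T^3$-Gowdy spacetimes can be extended
with a continuous metric. Such an extension exists if and only if the
asymptotic velocity equals one on an arc, and then a smooth extension
exists as well. The hypothesis under which Cacciatori and Ursino proved
$C^2$-inextendibility is therefore necessary and sufficient for
inextendibility in every class from $C^0$ to $C^\infty$. Nothing is
assumed about genericity or spikes, and the equivalence holds on every
covering space. We also locate the boundary of an arbitrary continuous
extension. A curve that reaches it also reaches the horizon of one of two
explicit smooth extensions, and the identity of the spacetime extends to
a homeomorphism between one-sided neighborhoods of the two endpoints.
The proof rests on the convexity of a power of the orbit area along
causal geodesics, and on a volume comparison that is balanced only at
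velocity one.
\end{abstract}

\maketitle
\pagestyle{plain}

\section*{Introduction}

Whether a maximal globally hyperbolic development can be continued may
depend on the regularity required of the continued metric. Unbounded
curvature excludes a $C^2$ metric, but it does not by itself exclude a
continuous one. For vacuum $T^3$-Gowdy spacetimes, Ringstr\"om constructed
an asymptotic velocity $v_\infty:S^1\to[0,\infty)$ for every solution
\cite{R06} and proved generic $C^2$-inextendibility \cite{R09}. Put
\[
 Z=\{\theta\in S^1:v_\infty(\theta)=1\}.
\]
Answering a question from \cite[Section~14.2]{R10}, Cacciatori and Ursino
\cite[Theorem~2.1]{CU} showed that the development is $C^2$-inextendible
whenever $Z$ has empty interior. Their argument needs second derivatives
of the extended metric in two places: to bound the Kretschmann scalar,
and to transport the Killing fields to the boundary. In this paper we
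remove all differentiability from their theorem, show that its hypothesis
is exact, and describe the continuous extensions that exist when the
hypothesis fails.

\subsection*{Main results: from critical arcs to extendibility}
For every smooth vacuum $T^3$-Gowdy spacetime in the areal class, and for
each of its covering spaces, Theorem~\ref{thm:main} gives
\[
 \boxed{\quad \inte Z=\varnothing
 \quad\Longleftrightarrow\quad C^0\text{-inextendibility}
 \quad\Longleftrightarrow\quad C^\infty\text{-inextendibility}.\quad}
\]
Extensions are not required to be symmetric or to satisfy field equations.
The generic classes of \cite{R05,R09} satisfy the condition on the left.
The theorem applies equally to high velocities, to degenerate or
accumulating spikes, and to critical sets of positive measure.

The second result is local. If $\inte Z\ne\varnothing$, there are two
smooth extensions $M^+$ and $M^-$, analogous to the two extensions of
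Misner space, each with a horizon over every component of $\inte Z$.
For a curve $\gamma$ in a spatially compact development $M$,
Theorem~\ref{thm:rigid} yields
\[
\begin{gathered}
 \gamma\text{ ends on the boundary of }M\text{ in some }C^0\text{-extension}\\
 \Longleftrightarrow\quad
 \gamma\text{ ends on the boundary of }M\text{ in }M^+\text{ or in }M^-.
\end{gathered}
\]
Near the two endpoints the boundaries are attached to $M$ with the same
topology. In particular, no continuous extension crosses the singular end
at an angle outside $\inte Z$, not even at an endpoint of a critical arc.

\subsection*{From collapse and from Cauchy data to censorship}
Two further criteria for $C^2$-inextendibility are given in \cite{CU}.
One is collapse of the transverse circle, which follows from
concentration of the leaves to a point. The other is a strict uniform
bound on the initial characteristic speeds. In
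Section~\ref{sec:criteria} both become criteria for
$C^0$-inextendibility, under weaker assumptions. Collapse is needed only
along a sequence of times, and the uniform bound is replaced by a bound on
weighted averages.

\subsection*{Earlier work, method and organization}
For smooth extensions, the connection between Cauchy horizons and arcs of
velocity one is due to Chru\'sciel and Lake \cite{CL}, who build on Chae
and Chru\'sciel \cite{CC}. The existence of a smooth extension over a
critical arc is essentially their result. We include a proof because we
need it under a weaker hypothesis and up to the ends of the arc.

At the continuous level, Sbierski proved the inextendibility of the
Schwarzschild spacetime \cite{Sb18,SbNote}, and Miethke adapted that proof
to the non-flat Kasner metrics \cite{Miethke}. See \cite{Gunara} for
further warped geometries, \cite{CK} for restrictions on continuous
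extensions through expanding singularities, and \cite{Le} for an
obstruction based on ratios of volume to distance. Anchored Lipschitz
extensions are locally unique up to the boundary \cite{SbUnique}. For
continuous extensions even the boundary topology can fail to be unique, as
Cameron and Sbierski showed in dimension two \cite{CS}.

From \cite{CU} we take the angular endpoint map and the idea of estimating
the volume of a boundary collar in two ways. The use of maximizing curves
in a boundary chart comes from Galloway, Ling and Sbierski \cite{GLS}, and
the confinement of timelike homotopies from \cite{Sb18,SbNote}. What
replaces curvature and Killing transport is convexity. A time function
that is convex along timelike geodesics must approach its boundary value
almost linearly in the chart distance $r$ (Lemma~\ref{lem:decay}). At an
endpoint of velocity $v$ this applies to the powers $t^k$ of the areal time
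with $k>b(v)$, whereas the remaining spacetime volume decays like
$t^{a(v)}$. Here
\[
 a(v)=\frac{v^2+3}2,\qquad
 b(v)=a(v)-\min\Bigl\{1,\frac{(v-1)^2}4\Bigr\}.
\]
A collar has volume of order $r$, and this forces $a(v)=b(v)$, that is
$v=1$, at almost every boundary point.

Section~\ref{sec:notation} sets up the equations and states the results
that we quote. Section~\ref{sec:main} contains the volume argument.
Section~\ref{sec:critical}, which is independent of it, treats critical
intervals and constructs $M^\pm$. The boundary of a general extension is
identified in Section~\ref{sec:rigid}, and Section~\ref{sec:criteria}
gives the two criteria.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The areal equations and the asymptotic velocity}
\label{sec:notation}

Let $P,Q,\lambda$ be smooth functions of $t>0$ and $\theta\in\R$, with
period $2\pi$ in $\theta$, and let
\begin{equation}\label{eq:metric}
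\begin{gathered}
 g=A^2(-dt^2+d\theta^2)+h,\qquad A=t^{-1/4}e^{\lambda/4},\\
 h=t\bigl[e^P(dx+Q\,dy)^2+e^{-P}dy^2\bigr].
\end{gathered}
\end{equation}
We consider $g$ on
\[
 M=(0,\infty)\times\R^3/\Lambda,
\]
where $\Lambda\subset2\pi\mathbb Z\times\R^2$ is any discrete group of
translations of $(\theta,x,y)$. The class studied in \cite{CU,R09} is
$\Lambda=(2\pi\mathbb Z)^3$, and its subgroups give the covering spaces.

Put $\tau=-\log t$ and regard $u=(P,Q)$ as a map into the hyperbolic
plane, with metric $dP^2+e^{2P}dQ^2$ and connection $D$. We assume
throughout the vacuum equations
\begin{gather}
 D_\tau u_\tau=e^{-2\tau}D_\theta u_\theta,\label{eq:wave}\\
 \lambda_\tau=-\cH,\qquad\lambda_\theta=-2\cJ,\qquad
 \cH=|u_\tau|^2+e^{-2\tau}|u_\theta|^2,\qquad
 \cJ=\langle u_\tau,u_\theta\rangle.\label{eq:lambda}
\end{gather}
In terms of the lapse $N=tA$,
\begin{gather}
 g=N^2(-d\tau^2+\bar g),\qquad \bar g=e^{2\tau}d\theta^2+N^{-2}h,\qquad
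 d\Vol_g=N^2\,d\tau\,d\theta\,dx\,dy,\label{eq:optical}\\
 \partial_\tau\log N^2=-\tfrac12(\cH+3),\qquad
 \partial_\theta\log N^2=-\cJ.\label{eq:lapse}
\end{gather}
We declare $\partial_\tau$ future directed, so that \emph{the singular end
$t=0$ lies in the future}. On compact intervals of $\tau$ the metric
$\bar g$ is uniformly comparable to the Euclidean one. Hence the level sets
of $t$ are Cauchy surfaces for every $\Lambda$. Causal curves, which are
taken to be locally Lipschitz, satisfy $|d\theta/dt|\le1$.

A \emph{$C^k$-extension} is a smooth isometric embedding of $M$ onto a
proper subset of a connected smooth four-manifold $\widetilde M$ with a
$C^k$ Lorentzian metric $\tilde g$. We identify $M$ with its image. An
\emph{exit curve} is a continuous curve $\gamma:[0,1)\to M$ that converges
in $\widetilde M$ to a point of $\partial M$. Every extension has one,
because $\widetilde M$ is path connected.

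\paragraph{The singular end.}
Our only input on the asymptotics at $t=0$ is the following result of
\cite{R06}, restated in \cite[Proposition~1]{R09}.

\begin{theorem}[Ringstr\"om]\label{thm:velocity}
Let $u$ be a smooth solution of \eqref{eq:wave} on $\R^2$. For each
$\psi\in\R$ there is a number $v_\infty(\psi)\ge0$ such that
\[
 |P_\tau|\to v_\infty(\psi),\qquad e^PQ_\tau\to0,\qquad
 e^{-\tau}|u_\theta|\to0
\]
as $\tau\to\infty$, uniformly for $|\theta-\psi|\le e^{-\tau}$.
\end{theorem}

The result is formulated there for periodic solutions, and the general
case follows by finite speed of propagation. Indeed, the data at $\tau=0$
can be changed outside $[\psi-1,\psi+1]$ to periodic data, and these have
a global evolution \cite{Moncrief}. When convenient we regard
$Z=\{v_\infty=1\}$ as a periodic subset of $\R$.

\paragraph{The expanding end.}
Timelike geodesics are complete in the direction of increasing $t$. This
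is \cite[Theorem~8]{R04}, in the arXiv numbering, if the metric depends on
$\theta$. Otherwise the metric is a Kasner metric, for which the property
is classical. It does not depend on $\Lambda$. By \cite{GLS}, a globally
hyperbolic spacetime that is past timelike geodesically complete has empty
past boundary in every $C^0$-extension; see also
\cite[Theorem~3.1]{SbNote}, where the extension need not be time oriented.
In our situation this reads as follows.

\begin{theorem}[Ringstr\"om; Galloway--Ling--Sbierski]\label{thm:expanding}
In a $C^0$-extension of $M$ there is no smooth timelike curve
$\gamma:[0,1]\to\widetilde M$ with $\gamma(1)\notin M$ whose restriction
to $[0,1)$ lies in $M$ and is past directed.
\end{theorem}

\section{Dense noncritical velocity and $C^0$-inextendibility}
\label{sec:main}

\begin{theorem}[Extension dichotomy]\label{thm:main}
For every spacetime $(M,g)$ of Section~\ref{sec:notation}, the following
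are equivalent:
\begin{enumerate}
\item[(i)] the set $\{\theta:v_\infty(\theta)\ne1\}$ is dense in $S^1$;
\item[(ii)] $(M,g)$ has no $C^0$-extension;
\item[(iii)] $(M,g)$ has no $C^\infty$-extension.
\end{enumerate}
\end{theorem}

The main step, carried out in this section, is to show that a continuous
extension makes $Z$ dense in some interval.

\paragraph{The optical metric and causal geodesics.}
For $v\ge0$ set
\[
 \delta(v)=\min\Bigl\{1,\frac{(v-1)^2}4\Bigr\},\qquad
 a(v)=\frac{v^2+3}2,\qquad b(v)=a(v)-\delta(v).
\]
Then $0<b(v)<a(v)$ for $v\ne1$, and $a(1)=b(1)=2$.

\begin{lemma}[Narrowing of the causal cones]\label{lem:cones}
As quadratic forms, $\partial_\tau\bar g\ge2\delta(|u_\tau|)\,\bar g$.
\end{lemma}
\begin{proof}
Write $h=e^{-\tau}(e_1^2+e_2^2)$ with $e_1=e^{P/2}(dx+Q\,dy)$ and
$e_2=e^{-P/2}dy$. Then
\[
 \partial_\tau(e_1^2+e_2^2)=P_\tau(e_1^2-e_2^2)+2e^PQ_\tau\,e_1e_2,
\]
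and this form has eigenvalues $\pm|u_\tau|$ relative to $e_1^2+e_2^2$.
By \eqref{eq:lapse},
\[
 \partial_\tau(N^{-2}h)\ge\Bigl(\frac{\cH+3}2-1-|u_\tau|\Bigr)N^{-2}h
 \ge\frac{(|u_\tau|-1)^2}2\,N^{-2}h.
\]
The other block of $\bar g$ has logarithmic derivative $2$.
\end{proof}

\begin{lemma}[Convex powers of the orbit area]\label{lem:convex}
Let $\psi\in\R$ and $v=v_\infty(\psi)$, and let
$\mathcal C_\psi=\{|\theta-\psi|\le t\}$ in the universal cover of $M$.
\begin{enumerate}
\item[(a)] For each $k>b(v)$ there is $t_1>0$ such that $t^k$ is convex
along every affinely parametrized causal geodesic segment in
$\mathcal C_\psi\cap\{t\le t_1\}$.
\item[(b)] Along a future inextendible causal curve in $\mathcal C_\psi$
one has $\log N^2/\log t\to a(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be the spatial part of the velocity of a causal geodesic, so that
$\bar g(X,X)\le\dot\tau^2$. The Euler--Lagrange equation for $\tau$ is
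\[
 -\frac d{d\sigma}(N^2\dot\tau)
 =\frac{\cH+3}4N^2\bigl(\dot\tau^2-\bar g(X,X)\bigr)
  +\frac12N^2(\partial_\tau\bar g)(X,X).
\]
Since $(\cH+3)/4\ge\delta(|u_\tau|)$, Lemma~\ref{lem:cones} bounds the
right side below by $\delta(|u_\tau|)N^2\dot\tau^2$. Expanding the left
side with \eqref{eq:lapse} and using
$|\dot\theta|\le e^{-\tau}|\dot\tau|$, we obtain
\[
 \ddot\tau\le
 \Bigl(\frac{\cH+3}2+e^{-\tau}|\cJ|-\delta(|u_\tau|)\Bigr)\dot\tau^2.
\]
By Theorem~\ref{thm:velocity}, $|u_\tau|\to v$, $\cH\to v^2$ and
$e^{-\tau}\cJ\to0$ uniformly in $\mathcal C_\psi$. The bracket therefore
tends to $b(v)$. As
$\frac{d^2}{d\sigma^2}t^k=kt^k(k\dot\tau^2-\ddot\tau)$, this proves (a).
The same limits and \eqref{eq:lapse} give $d\log N^2/d\tau\to-a(v)$ along
the curve in (b).
\end{proof}

\paragraph{One-sided charts.}
Fix a $C^0$-extension and an exit curve $\gamma$ with endpoint $p$. The
next lemma is a version of the graph descriptions in \cite{GL} and
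\cite[Proposition~2.2]{SbNote}.

\begin{lemma}[Boundary graph]\label{lem:chart}
There is a chart
$\cU=\{(\xi,z)\in\R\times\R^3:|\xi|<3\varepsilon_0,\ |z|<\varepsilon_0\}$
centered at $p$ with the following properties.
\begin{enumerate}
\item[(a)] Nonzero vectors with $|\dot z|\le|\dot\xi|/2$ are timelike, and
causal vectors satisfy $|\dot z|<2|\dot\xi|$.
\item[(b)] The component $\Omega$ of $M\cap\cU$ that contains the tail of
$\gamma$ equals $\{\xi<f(z)\}$, where $f$ is $2$-Lipschitz and $f(0)=0$.
The graph of $f$ lies in $\partial M$, and $\partial_\xi$ is future
directed on $\Omega$.
\item[(c)] The function $t|_\Omega$ extends continuously by zero to the
graph.
\end{enumerate}
\end{lemma}
\begin{proof}
Property (a) holds in any sufficiently small chart in which $\tilde g(p)$
is the Minkowski metric. Since $\Omega$ is connected, we can make
$\partial_\xi$ future directed there by reflecting $\xi$. No boundary
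point of $\Omega$ in $\cU$ belongs to $M$. Theorem~\ref{thm:expanding}
thus shows that a straight segment in $\cU$ with
$\dot\xi\le-2|\dot z|$ which starts in $\Omega$ stays in $\Omega$. Because
$p\in\overline\Omega\setminus\Omega$, it follows that
\[
 \{\xi<-2|z|\}\subset\Omega\subset\{\xi<2|z|\},
\]
and that (b) holds with $f(z)=\sup\{\xi:(\xi,z)\in\Omega\}$. Each vertical
line in $\Omega$ is future inextendible in $M$, so $t$ decreases to zero
along it. By Dini's theorem this convergence is locally uniform in $z$,
which gives (c).
\end{proof}

The set $\Omega$ is contractible. We fix a lift of it to the universal
cover of $M$, so that $\theta,x,y$ are real functions on $\Omega$. Put
\[
 B=\{|z|\le\varepsilon_0/2\},\qquad c_z(r)=(f(z)-r,z),\qquad p_z=c_z(0).
\]
Choose $r_0>0$ so that the closed coordinate balls of radius $3r_0$ about
the points $p_z$, $z\in B$, lie in $\cU$, and let
\[
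 \Omega_0=\{c_z(r):z\in B,\ 0<r\le r_0\}.
\]
Since $|d\theta/dt|<1$ along $c_z$, the limit
$\Theta(z)=\lim_{r\to0}\theta(c_z(r))$ exists and
\begin{equation}\label{eq:endpoint}
 |\theta(c_z(r))-\Theta(z)|<t(c_z(r)).
\end{equation}
By Lemma~\ref{lem:chart}(c) the limit is uniform on $B$. Hence $\Theta$ is
continuous.

We will repeatedly use the following observation. For $z\in B$ and
$0<\rho<r\le r_0$,
\begin{equation}\label{eq:confine}
\begin{gathered}
 \text{every causal curve in $\cU$ from $c_z(r)$ to $c_z(\rho)$ lies in}\\
 \{q\in\Omega:\ |q-p_z|\le3r,\ t(q)\ge t(c_z(\rho))\}.
\end{gathered}
\end{equation}
The bound on $|q-p_z|$ follows from Lemma~\ref{lem:chart}(a). If the curve
is followed backwards from $c_z(\rho)$, then $t$ increases for as long as
it remains in $\Omega$, so it cannot reach the graph. By
Lemma~\ref{lem:chart}(c) the set in \eqref{eq:confine} is compact.

Let $\Delta_z(r)$ be the union of these curves over all $\rho\in(0,r)$.
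This set increases with $r$, and on it
\begin{equation}\label{eq:diamond}
 |\theta-\Theta(z)|<t\le t(c_z(r)).
\end{equation}

\paragraph{Convexity and the distance to the boundary.}
\begin{lemma}[Almost linear decay]\label{lem:decay}
For each $\alpha\in(0,1)$ there is $r_\alpha\in(0,r_0]$ with the following
property. Let $z\in B$ and $0<r_1\le r_\alpha$. Let
$\phi:\Delta_z(r_1)\to\R$ be nonincreasing along future directed causal
curves and convex along affinely parametrized timelike geodesics in
$\Delta_z(r_1)$. If $\phi(c_z(r))\to0$ as $r\to0$, then
\[
 0\le\phi(c_z(r))\le2\,(r/r_1)^\alpha\,\phi(c_z(r_1))\qquad(0<r\le r_1).
\]
\end{lemma}
\begin{proof}
Put $\mu=2^{-1/\alpha}<1/2$, and choose $\varepsilon\in(0,1/2)$ with
\begin{equation}\label{eq:eps}
 2\sqrt{8\varepsilon}\le\frac{1-\varepsilon}{2(1+\varepsilon)}-\mu.
\end{equation}
For $z\in B$ take affine coordinates $(\eta,w)\in\R\times\R^3$ centered at
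$p_z$ such that $\partial_\eta=\partial_\xi$ and
$\tilde g(p_z)=\ell^2(-d\eta^2+|dw|^2)$, where $\ell=\ell(z)>0$. Thus
$c_z(r)=(-r,0)$. The linear parts of these coordinate changes and their
inverses are bounded uniformly in $z$. By uniform continuity of $\tilde g$
there is $r_\alpha\le r_0$, independent of $z$, such that
\begin{equation}\label{eq:nearflat}
 \bigl|\ell^{-2}\tilde g(X,X)+\dot\eta^2-|\dot w|^2\bigr|
 \le\varepsilon(\dot\eta^2+|\dot w|^2),\qquad X=(\dot\eta,\dot w),
\end{equation}
on the ball $\{|q-p_z|\le3r_\alpha\}$ of the original chart.

Let $0<\rho<r\le r_1$. The causal curves in \eqref{eq:confine},
parametrized by $\xi$, are uniformly Lipschitz and stay in a compact subset
of the smooth spacetime $\Omega$. By the Arzel\`a--Ascoli theorem and upper
semicontinuity of length, one of them has maximal length $\mathsf L>0$. It
maximizes in $\Omega$, and is therefore a timelike geodesic.

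Parametrize this geodesic by $\eta\in[-r,-\rho]$. By \eqref{eq:nearflat}
its length element is at most
$\ell(1+\varepsilon-|\dot w|^2/4)\,d\eta$. That of the vertical segment is
at least $\ell(1-\varepsilon)\,d\eta$. Hence
\[
 (1-\varepsilon)(r-\rho)\le\mathsf L/\ell
 \le(1+\varepsilon)(r-\rho)-\frac14\int_{-r}^{-\rho}|\dot w|^2\,d\eta.
\]
By Cauchy--Schwarz, $|w|\le\sqrt{8\varepsilon}\,r$ along the geodesic. Let
$m$ be its midpoint with respect to proper time. The second half has length
$\mathsf L/2\le\ell(1+\varepsilon)(-\rho-\eta(m))$, and so
\[
 -\eta(m)\ge\frac{1-\varepsilon}{2(1+\varepsilon)}\,r.
\]
By \eqref{eq:eps}, the straight segment from $m$ to $c_z(\mu r)$ has
$\dot\eta>0$ and $|\dot w|\le\dot\eta/2$. It is future timelike by
\eqref{eq:nearflat}, and therefore lies in $\Delta_z(r)$.

Writing $F(r)=\phi(c_z(r))$, monotonicity and convexity now give
\[
 F(\mu r)\le\phi(m)\le\tfrac12\bigl(F(r)+F(\rho)\bigr).
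\]
Letting $\rho\to0$ we find $F(\mu r)\le F(r)/2$. Thus
$F(\mu^jr_1)\le\mu^{j\alpha}F(r_1)$ for all $j\ge0$. The assertion follows
because $F$ is nondecreasing and $\mu^{-\alpha}=2$.
\end{proof}

Fix $z\in B$ and let $v=v_\infty(\Theta(z))$. By \eqref{eq:diamond} and
Lemma~\ref{lem:convex}(a), Lemma~\ref{lem:decay} applies to $\phi=t^k$ for
every $k>b(v)$ and $\alpha<1$, once $r_1$ is small. Together with
Lemma~\ref{lem:convex}(b), this gives
\begin{equation}\label{eq:exponents}
 \boxed{\quad
 \liminf_{r\to0}\frac{\log t(c_z(r))}{\log r}\ge\frac1{b(v)},\qquad
 \liminf_{r\to0}\frac{\log N^2(c_z(r))}{\log r}\ge\frac{a(v)}{b(v)}.\quad}
\end{equation}
We will not need these estimates to be uniform in $z$. This is why spikes
require no separate treatment.

\paragraph{The volume of a collar.}
\begin{lemma}[Sublevel sets of the lapse]\label{lem:volume}
For each $\alpha\in(0,1)$ there is $C_\alpha$ such that, for every
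interval $I\subset\R$ and every $\varepsilon>0$,
\[
 \Vol_g\{q\in\Omega_0:\ \theta(q)\in I,\ N^2(q)\le\varepsilon\}
 \le C_\alpha|I|\,\varepsilon^\alpha.
\]
\end{lemma}
\begin{proof}
Let $\tau_0=\min_{z\in B}\tau(c_z(r_0))$. By Lemma~\ref{lem:cones} and
periodicity, $\bar g$ is bounded below by a positive multiple of the
Euclidean metric for $\tau\ge\tau_0$. Integration along the curves $c_z$
gives $|x|+|y|\le C(1+\tau-\tau_0)$ on $\Omega_0$. By \eqref{eq:lapse},
$N^2\le Ce^{-3(\tau-\tau_0)/2}$ for $\tau\ge\tau_0$. Hence the section of
$\Omega_0$ at fixed $(\tau,\theta)$ has coordinate area at most
$C_\alpha'N^{-2(1-\alpha)}$. By \eqref{eq:optical} the volume in question
is at most
\[
 C_\alpha'\int_I\int_{\{\tau\ge\tau_0:\,N^2\le\varepsilon\}}
 N^{2\alpha}\,d\tau\,d\theta.
\]
Finally $N^{2\alpha}\le-\frac2{3\alpha}\partial_\tau N^{2\alpha}$, so the
inner integral is at most $\frac2{3\alpha}\varepsilon^\alpha$.
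\end{proof}

\begin{prop}[Distribution of the angular endpoints]\label{prop:endpoints}
For almost every $z\in B$ one has $\Theta(z)\in Z$, and every level set of
$\Theta$ has measure zero. Consequently $J=\Theta(B)$ is a compact interval
of positive length in which $Z$ is dense.
\end{prop}
\begin{proof}
The volume density of $\tilde g$ is bounded below on the closure of
$\Omega_0$. By Fubini's theorem there is $c_0>0$ such that, for all closed
sets $E\subset B$ and all $r\le r_0$,
\begin{equation}\label{eq:collar}
 \Vol_g\{c_z(\rho):z\in E,\ 0<\rho\le r\}\ge c_0|E|\,r.
\end{equation}
If $\Theta(z)\notin Z$, then $a(v)/b(v)>1$ in \eqref{eq:exponents}. So $z$
belongs to one of the closed sets
\[
 E_n=\{z\in B:\ N^2(c_z(r))\le r^{1+1/n}\text{ for }0<r\le r_0/n\},
 \qquad n\ge1.
\]
The function $\theta$ is bounded on $\Omega_0$. Thus \eqref{eq:collar} and
Lemma~\ref{lem:volume} give $|E_n|\,r\le Cr^{\alpha(1+1/n)}$ for small $r$.
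Taking $\alpha>n/(n+1)$ and letting $r\to0$ shows that $|E_n|=0$.

It remains to consider a level set $\{\Theta=\psi\}$ with $\psi\in Z$.
Since $a(1)=b(1)=2$, it is by \eqref{eq:exponents} the union of the closed
sets
\[
 E_n'=\{z\in B:\ \Theta(z)=\psi,\ t(c_z(r))\le r^{2/5},\
 N^2(c_z(r))\le r^{4/5}\text{ for }0<r\le r_0/n\}.
\]
By \eqref{eq:endpoint}, $|\theta-\psi|\le r^{2/5}$ on the collar of
thickness $r$ over $E_n'$. Lemma~\ref{lem:volume} with $\alpha=7/8$ gives
$|E_n'|\,r\le Cr^{2/5}r^{7/10}=Cr^{11/10}$. Hence $|E_n'|=0$.

The continuous function $\Theta$ is therefore not constant on the ball
$B$, and $J$ is a compact interval of positive length. The preimage of a
nonempty open subinterval of $J$ is nonempty and open in $B$. It has
positive measure, so the subinterval meets $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M$ has a $C^0$-extension, Proposition~\ref{prop:endpoints} provides an
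interval $J$ in which $Z$ is dense. Theorem~\ref{thm:critical} below shows
that $J\subset Z$. Thus (i) implies (ii). Clearly (ii) implies (iii). If
(i) fails, Corollary~\ref{cor:smooth} below gives a smooth extension.
\end{proof}

\section{Critical intervals and smooth horizons}\label{sec:critical}

Put $s=t^2$, so that $\partial_\tau=-2s\partial_s$. In this section $J$
denotes a compact interval of positive length, and
\[
 \cD_J=\{(s,\theta):s>0,\ \dist(\theta,J)^2\le s\}
\]
is the union of the cones $|\theta-\psi|\le t$ over $\psi\in J$. Let
$\cA_J$ be the algebra of smooth functions on $\{s>0\}$ all of whose
derivatives $\partial_s^j\partial_\theta^k$, $j,k\ge0$, are bounded on
$\cD_J\cap\{s\le1\}$. The set $\cD_J$ is convex. These derivatives
therefore extend continuously to $\{0\}\times J$, and by Whitney's theorem
\cite{Whitney} every element of $\cA_J$ agrees on $\cD_J$ with a smooth
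function on $\R^2$.

\begin{theorem}[Normal form over a critical interval]\label{thm:critical}
Suppose that $Z$ is dense in $J$. Then $J\subset Z$ and $\log A\in\cA_J$.
Moreover, there are linear coordinates $(\bar x,\bar y)$ on the
$(x,y)$-plane and functions $\beta,\omega,\chi\in\cA_J$ such that
\begin{equation}\label{eq:normal}
 g=A^2(-dt^2+t^2d\bar y^2+d\theta^2)
 +e^\beta(d\bar x+\omega\vartheta)^2+\chi\,\vartheta^2,
 \qquad\vartheta=s\,d\bar y,
\end{equation}
and $A^2+s\chi$ is a positive constant multiple of $e^{-\beta}$.
\end{theorem}

We reduce the statement to velocity zero by inversions and Gowdy--Ernst
transformations. This procedure comes from \cite{RW01,R06}; for the
regularity at velocities zero and one, compare \cite{CC,CL}.

\paragraph{Regularity at velocity zero.}
Call a smooth function $F$ on $\{s>0\}$ \emph{tame} if for each $j$ there
is an integer $n_j\ge0$ such that
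$\partial_s^j\partial_\theta^kF=O(s^{-n_j})$ on $\cD_J\cap\{s\le1\}$ for
every $k$.

\begin{lemma}[From the interval to its cones]\label{lem:tame}
A tame function whose derivatives of all orders are bounded on
$(0,1]\times J$ belongs to $\cA_J$. If $F\in\cA_J$ and $\partial_s^iF=0$ on
$\{0\}\times J$ for $0\le i<n$, then $F\in s^n\cA_J$.
\end{lemma}
\begin{proof}
Expand $\partial_s^j\partial_\theta^kF$ in $\theta$ about the nearest point
of $J$, with a remainder of order $2n_j$. The coefficients are bounded by
assumption. The remainder is bounded because $\dist(\theta,J)^2\le s$. For
the second assertion, $s^{-n}F$ is tame, and it is smooth on
$[0,1]\times J$ by Taylor's formula in $s$.
\end{proof}

The characteristic fields $Y_\pm=u_\tau\pm e^{-\tau}u_\theta$ satisfy, by
\eqref{eq:wave},
\begin{equation}\label{eq:char}
 \nabla_\pm Y_\pm=\tfrac12(Y_\mp-Y_\pm),\qquad
 \nabla_\pm=D_\tau\mp e^{-\tau}D_\theta.
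\end{equation}

\begin{lemma}[Low velocity]\label{lem:low}
Let $u$ be a smooth solution of \eqref{eq:wave} on $\R^2$.
\begin{enumerate}
\item[(a)] If $v_\infty(\psi)<1$, then $v_\infty$ is continuous on a
neighborhood of $\psi$.
\item[(b)] If $v_\infty=0$ on $J$, then $P,Q\in\cA_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given $J$, let $\|X\|(\tau)$ be the supremum of $|X|$ over
$\dist(\theta,J)\le e^{-\tau}$. For a pair $X_\pm$ take the larger of the
two suprema. Suppose that $\nabla_\pm X_\pm=\frac12(X_\mp-X_\pm)+S_\pm$.
Backward characteristics stay in $\cD_J$, and integration along them gives
\[
 e^{\tau/2}\|X\|(\tau)\le e^{\tau_1/2}\|X\|(\tau_1)
 +\int_{\tau_1}^\tau e^{\sigma/2}\bigl(\tfrac12\|X\|+\|S\|\bigr)d\sigma.
\]
By Gronwall's inequality,
\begin{equation}\label{eq:max}
 \|X\|(\tau)\le\|X\|(\tau_1)+\int_{\tau_1}^\tau\|S\|\,d\sigma.
\end{equation}
In particular $\|Y\|$ is nonincreasing.

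Assume that $\|Y\|(\tau_1)\le m$, where $m>0$. For $k\ge1$ put
\[
 \mathsf e_k=\|D_\theta^kY\|+m\|D_\theta^{k-1}u_\theta\|.
\]
The curvature tensor $R$ of the target is parallel and satisfies
$|R(X,X')X''|\le|X||X'||X''|$. Moreover,
$[\nabla_\pm,D_\theta]=R(Y_\mp,u_\theta)$ and
$[D_\tau,D_\theta]=R(u_\tau,u_\theta)$. Consequently
\begin{align*}
 \nabla_\pm D_\theta^kY_\pm&=\tfrac12D_\theta^k(Y_\mp-Y_\pm)
   +R(Y_\mp,D_\theta^{k-1}u_\theta)Y_\pm+\cdots,\\
 D_\tau D_\theta^{k-1}u_\theta&=\tfrac12D_\theta^k(Y_++Y_-)+\cdots.
\end{align*}
The omitted terms vanish for $k=1$. For $k\ge2$ they are trilinear in lower
derivatives, and are bounded by $C(1+\sum_{i<k}\mathsf e_i)^3$. Apply
\eqref{eq:max} to the first equation and integrate the second at fixed
$\theta$. This gives
\[
 \mathsf e_k(\tau)\le\mathsf e_k(\tau_1)
 +\int_{\tau_1}^\tau\Bigl(m\,\mathsf e_k
 +C_k\Bigl(1+\sum_{i<k}\mathsf e_i\Bigr)^3\Bigr)d\sigma,\qquad C_1=0.
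\]
By induction,
\begin{equation}\label{eq:growth}
 \mathsf e_k=O\bigl(e^{3^{k-1}m\tau}\bigr).
\end{equation}

To prove (a), choose $m$ with $v_\infty(\psi)<m<1$. By
Theorem~\ref{thm:velocity} there is $\tau_1$ such that
$|Y_\pm|(\tau_1,\theta)<m$ for $|\theta-\psi|\le e^{-\tau_1}$. By
continuity, $\|Y\|(\tau_1)\le m$ for a small interval $J$ centered at
$\psi$. On this interval
\[
 D_\tau u_\tau=\tfrac12e^{-\tau}D_\theta(Y_+-Y_-)=O(e^{-(1-m)\tau}),
\]
so $|u_\tau|$ converges uniformly to $v_\infty$.

In (b), the same choice can be made at each point of $J$ with any $m>0$. A
finite cover shows that $\|Y\|\to0$. By \eqref{eq:growth}, all
$D_\theta^ku_\tau$ and $D_\theta^ku_\theta$ are $O(e^{\varepsilon\tau})$ on
$\cD_J\cap\{s\le1\}$, for every $\varepsilon>0$. Integrating
\eqref{eq:wave} from $\tau=\infty$ gives
\begin{equation}\label{eq:fast}
 |u_\tau|=O(e^{-(2-\varepsilon)\tau})\qquad\text{uniformly on }J.
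\end{equation}
Since $e^{-\tau}|u_\theta|$ is bounded, it follows that $u$ maps
$\cD_J\cap\{s\le1\}$ into a compact set. The coordinate derivatives
$\partial_\theta^ku$ and $\partial_\theta^ku_\tau$ are thus
$O(e^{\varepsilon\tau})$ there for every $\varepsilon>0$. By the equation,
the same holds for all $\partial_\tau^j\partial_\theta^ku$. Hence $P$ and
$Q$ are tame, and by Lemma~\ref{lem:tame} it suffices to bound their
derivatives on $(0,1]\times J$.

Apply the interpolation inequality
$\|F\|_{C^k(J)}\le C\|F\|_{C^0(J)}^{1-k/l}\|F\|_{C^l(J)}^{k/l}$ to
$F=u_\tau$, with $l$ large. By \eqref{eq:fast},
$\partial_\theta^ku_\tau=O(e^{-\tau})$ for every $k$. Thus
$\partial_\theta^ku$ and $\sqrt s\,\partial_\theta^ku_s$ are bounded. With
$\Gamma$ denoting the Christoffel symbols of the target, \eqref{eq:wave}
becomes
\begin{equation}\label{eq:fuchs}
 \partial_s(su_s)=S,\qquad
 S=\tfrac14\bigl(u_{\theta\theta}+\Gamma(u)(u_\theta,u_\theta)\bigr)
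 -s\,\Gamma(u)(u_s,u_s).
\end{equation}
As $su_s\to0$, we have
\begin{equation}\label{eq:average}
 u_s(s,\theta)=\int_0^1S(\nu s,\theta)\,d\nu.
\end{equation}
All $\partial_\theta^kS$ are bounded, and hence so are all
$\partial_\theta^ku_s$.

Suppose now that $\partial_s^i\partial_\theta^ku$ is bounded for $i\le j$
and all $k$, where $j\ge1$. Applying $\partial_s^{j-1}\partial_\theta^k$ to
\eqref{eq:fuchs} bounds $s\,\partial_s^{j+1}\partial_\theta^ku$. In
$\partial_s^j\partial_\theta^kS$, every term with $j+1$ derivatives in $s$
on one factor carries the coefficient $s$. So
$\partial_s^j\partial_\theta^kS$ is bounded, and \eqref{eq:average} bounds
$\partial_s^{j+1}\partial_\theta^ku$. This completes the induction.
\end{proof}

\paragraph{Integer velocities.}
Two transformations act on the smooth solutions of \eqref{eq:wave} on
$\R^2$. The \emph{inversion} is the involutive isometry of the target
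given by
\begin{equation}\label{eq:inversion}
\begin{aligned}
 \check P&=P+\log(Q^2+e^{-2P})=-P+\log(1+e^{2P}Q^2),\\
 \check Q&=\frac Q{Q^2+e^{-2P}}=\frac{e^{2P}Q}{1+e^{2P}Q^2}.
\end{aligned}
\end{equation}
It corresponds to exchanging $x$ and $y$ in \eqref{eq:metric}. The
\emph{Gowdy--Ernst transformation} is defined, up to an additive constant
in $\hat Q$, by
\begin{equation}\label{eq:GE}
 \hat P=\tau-P,\qquad \hat Q_s=\tfrac12e^{2P}Q_\theta,\qquad
 \hat Q_\theta=2s\,e^{2P}Q_s.
\end{equation}
Applying it a second time, with a suitable constant, returns $u$.

We say that $u$ has \emph{order} $n\in\mathbb Z$ on $J$ if
$P-n\tau\in\cA_J$ and $Q\in\cA_J$, and if, in case $n\ge1$,
\[
 Q-Q_*\in s^n\cA_J\qquad\text{for a constant }Q_*.
\]
Then $P_\tau\to n$, so $v_\infty=|n|$ on $J$.

\begin{lemma}[Preservation of integer order]\label{lem:order}
If $u$ has an order on $J$, then so do its inversion and its Gowdy--Ernst
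transforms.
\end{lemma}
\begin{proof}
Let $n$ be the order, so that $e^{\pm2P}\in s^{\mp n}\cA_J$. If $n\le0$, or
if $n\ge1$ and $Q_*=0$, the second expressions in \eqref{eq:inversion} show
that the inversion has order $-n$. If $n\ge1$ and $Q_*\ne0$, then
$Q^2+e^{-2P}\in Q_*^2+s^n\cA_J$. The first expressions then give order $n$,
with constant $1/Q_*$.

For \eqref{eq:GE} we have $\hat P-(1-n)\tau\in\cA_J$. If $n\ge1$, both
derivatives of $\hat Q$ lie in $\cA_J$, and hence so does $\hat Q$. If
$n\le0$, then $\hat Q_s\in s^{-n}\cA_J$ and $\hat Q_\theta\in s\cA_J$. In
this case $\hat Q\in\cA_J$ takes a constant value $\hat Q_*$ on
$\{0\}\times J$, and Lemma~\ref{lem:tame} gives
$\hat Q-\hat Q_*\in s^{1-n}\cA_J$. In both cases the new order is $1-n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By Theorem~\ref{thm:velocity}, $P_\tau$ tends to $\pm v_\infty$ at each
$\theta$. Inversion preserves $v_\infty$. If the limit of $P_\tau$ at a
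point is negative, that of $\check P_\tau$ is positive, because
$\check P\ge-P$. The transformation \eqref{eq:GE} replaces the velocity by
$|1-\lim P_\tau|$. In particular, both transformations take integer
velocities to integer velocities.

Fix $\psi\in J$. If $v_\infty(\psi)\ge1$, then \eqref{eq:GE}, preceded if
necessary by an inversion, lowers the velocity at $\psi$ by one. After
finitely many steps we obtain a solution $u'$ whose velocity is less than
one at $\psi$ and is an integer at every point of the original set $Z$. By
Lemma~\ref{lem:low}(a) this velocity is continuous and less than one near
$\psi$. Since $Z$ is dense in $J$, it vanishes on
$J'=J\cap[\psi-\varepsilon,\psi+\varepsilon]$ for some $\varepsilon>0$. By
Lemma~\ref{lem:low}(b), $u'$ has order zero on $J'$.

Undoing the transformations and using Lemma~\ref{lem:order}, we see that
$u$ has an order $n$ on $J'$. As $J'$ meets $Z$, we have $n=\pm1$. The
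number $n=\lim P_\tau$ and, if $n=1$, the number $Q_*=\lim Q$ are thus
locally constant on $J$. A finite cover shows that $u$ has order $\pm1$ on
$J$. In particular $J\subset Z$.

If $n=-1$, exchange $x$ and $y$. If $n=1$, replace $x$ by $x+Q_*y$. These
changes do not affect $A$, $\cH$ or $\cJ$, and afterwards
\[
 \beta:=P-\tau\in\cA_J,\qquad Q\in s\cA_J,\qquad
 h=e^\beta(dx+Q\,dy)^2+s\,e^{-\beta}dy^2.
\]
Substitution in \eqref{eq:lambda} gives $\cH-1\in s\cA_J$ and
$\cJ-\beta_\theta\in s\cA_J$. Since
\[
 \partial_s\log A^2=\frac{\cH-1}{4s},\qquad\partial_\theta\log A^2=-\cJ,
\]
we conclude that $\log A\in\cA_J$, and that $A^2e^\beta$ equals a constant
$\kappa^{-2}$ on $\{0\}\times J$, with $\kappa>0$. By Lemma~\ref{lem:tame},
$\kappa^{-2}e^{-\beta}=A^2+s\chi$ with $\chi\in\cA_J$. Now
\eqref{eq:normal} holds with $\bar x=x$, $\bar y=\kappa y$ and
$\omega=Q/(\kappa s)$.
\end{proof}

\paragraph{Kruskal coordinates and the two extensions.}
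We use the usual coordinates for a nondegenerate Killing horizon; compare
\cite{RaczWald}. With $U=te^{\bar y}$ and $V=te^{-\bar y}$, formula
\eqref{eq:normal} becomes
\begin{equation}\label{eq:kruskal}
\begin{gathered}
 g=A^2(-dU\,dV+d\theta^2)+e^\beta(d\bar x+\omega\vartheta)^2
 +\chi\,\vartheta^2,\\
 s=UV,\qquad\vartheta=\tfrac12(V\,dU-U\,dV).
\end{gathered}
\end{equation}
Extend $\log A,\beta,\omega,\chi$ smoothly from $\cD_J$ to $\R^2$. Then
\eqref{eq:kruskal} defines a smooth tensor $\hat g$ on $\R^4$. It agrees
with $g$ on the part $UV>0$ of the closed set
\[
 \cK_J=\{(U,V,\theta,\bar x):\ U,V\ge0,\ \dist(\theta,J)^2\le UV\}.
\]
On that part, which is dense in $\cK_J$, the volume density in the new
coordinates is a constant multiple of $A^2$. By continuity $\hat g$ is
Lorentzian on an open neighborhood $\widehat M$ of $\cK_J$.

\begin{cor}[Smooth horizons]\label{cor:smooth}
If $\inte Z\ne\varnothing$, then $M$ has smooth extensions $M^+$ and $M^-$
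in which $(s,\theta,\bar x,y^\pm)$, with $y^\pm=\bar y\pm\log t$, are local
coordinates across $\{s=0\}$ over each component of $\inte Z$.
\end{cor}
\begin{proof}
Let $I$ be a component of $\inte Z\subset S^1$. The constants $n$, $Q_*$
and $\kappa$, and hence the coordinates $(\bar x,\bar y)$, are the same for
all compact intervals in the lift of $I$ to $\R$. The coefficients in
\eqref{eq:normal} are therefore smooth functions on $[0,\infty)\times I$.
We have
\[
 -dt^2+t^2d\bar y^2=s\,(dy^\pm)^2\mp ds\,dy^\pm,\qquad
 \vartheta=s\,dy^\pm\mp\tfrac12ds,
\]
and the volume density is again a constant multiple of $A^2$. Extending the
coefficients smoothly gives a Lorentzian metric on a region
$\{s>-\varepsilon(\theta),\ \theta\in I\bmod2\pi\}$ of $\R^4$, where
$\varepsilon$ is a positive continuous function on $I$. The group $\Lambda$
acts on this region by isometric translations of $(\theta,\bar x,y^\pm)$.

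For each $I$, glue the quotient to $M$ along $\{s>0,\ \theta\in I\}$. The
result is connected and second countable. It is Hausdorff, because
$(s,\theta\bmod2\pi)$ is continuous on it and two points with the same value
lie in a common open piece.
\end{proof}

The manifolds with boundary $\overline M{}^\pm=\{s\ge0\}\subset M^\pm$ do
not depend on how the coefficients were extended. We do not assert that the
region $s<0$ is vacuum.

\section{Rigidity of the boundary of a continuous extension}
\label{sec:rigid}

Let $\gamma$ be an exit curve with endpoint $p$. A \emph{one-sided
neighborhood} of $p$ is a neighborhood of $p$ in the set $\{\xi\le f(z)\}$
of Lemma~\ref{lem:chart}.

\begin{theorem}[Location and topology of the boundary]\label{thm:rigid}
Let $(M,g)$ be as in Section~\ref{sec:notation}, and let $\gamma$ be an exit
curve in a $C^0$-extension, with endpoint $p$.
\begin{enumerate}
\item[(a)] Along $\gamma$ one has $t\to0$, and $\theta$ converges to a point
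of $\inte Z$.
\item[(b)] Suppose that the symmetry orbits are compact, as they are for
$\Lambda=(2\pi\mathbb Z)^3$. Then the identity of $M$ extends to a
homeomorphism from a one-sided neighborhood of $p$ onto an open subset of
$\overline M{}^+$ or of $\overline M{}^-$. In particular, $\gamma$ is an
exit curve of $M^+$ or of $M^-$.
\end{enumerate}
\end{theorem}

By Corollary~\ref{cor:smooth}, every point of $\inte Z$ occurs in (a).

We keep the notation of Section~\ref{sec:main} and put $J=\Theta(B)$. By
Proposition~\ref{prop:endpoints}, Theorem~\ref{thm:critical} applies to $J$.
By \eqref{eq:diamond}, the injective map
\[
 G=(U,V,\theta,\bar x):\Omega\to\R^4
\]
sends each $\Delta_z(r_0)$, $z\in B$, into the interior of $\cK_J$, where
$\hat g=g$.

\begin{lemma}[Continuity at the boundary]\label{lem:continuity}
The map $G|_{\Omega_0}$ extends continuously to
$\overline\Omega_0=\Omega_0\cup\{p_z:z\in B\}$.
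\end{lemma}
\begin{proof}
Let $t_0=\max_{\Omega_0}t$. On $\cK_J\cap\{0<t\le t_0\}$ the coefficients in
\eqref{eq:normal} are bounded, and $e^\beta$ and $A^2+s\chi$ are bounded
away from zero. Hence there is $C>0$ such that causal vectors there satisfy
\begin{equation}\label{eq:speeds}
 t\,|d\bar y|\le(1+Cs)|dt|,\qquad|d\bar x|\le C|dt|,\qquad|d\theta|\le|dt|.
\end{equation}
Thus $\theta(c_z(r))$ and $\bar x(c_z(r))$ converge uniformly on $B$ as
$r\to0$.

Put $U'=e^{Cs}U$ and $V'=e^{Cs}V$. Their logarithmic differentials are
$(t^{-1}+2Ct)\,dt\pm d\bar y$. By \eqref{eq:speeds}, both functions are
nonincreasing along future directed causal curves. Their gradients are
therefore causal and lie in the same half of the cone. The Jacobian of
$(U,V)\mapsto(U',V')$ is $e^{2Cs}(1+2Cs)$, so these gradients are linearly
independent, also at $s=0$. By continuity,
\[
 T=U'+V'
\]
has timelike $\hat g$-gradient on the whole of $\cK_J\cap\{t\le t_0\}$.

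By the monotonicity of $U',V'$ and by \eqref{eq:speeds}, all the sets
$G(\Delta_z(r_0))$ lie in one compact subset of $\cK_J\cap\{t\le t_0\}$. On
this subset there is $K>0$ with $|\nabla^2T(X,X)|\le K\,dT(X)^2$ for every
causal $X$. It follows that $e^{KT}$ is convex along the timelike geodesics
in $\Delta_z(r_0)$. Apply Lemma~\ref{lem:decay}, with $\alpha=1/2$ and
$r_1=r_{1/2}$, to
\[
 \phi=e^{KT}-\lim_{\rho\to0}e^{KT(c_z(\rho))}.
\]
It gives $\phi(c_z(r))\le C'r^{1/2}$ with $C'$ independent of $z$. So
$T(c_z(r))$ converges uniformly on $B$. As $U'$ and $V'$ are both monotone,
each of them converges uniformly, and then so do $U$ and $V$.
\end{proof}

\begin{lemma}[Separation of boundary points]\label{lem:injective}
The extended map $G$ is injective on $\overline\Omega_0$.
\end{lemma}
\begin{proof}
We have $UV>0$ on $\Omega_0$ and $UV=0$ at the points $p_z$. It therefore
suffices to show that $G(p_z)=G(p_{z'})$ implies $z=z'$. Call the common
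image $\hat p$. Let $\mathcal N$ be a geodesically convex neighborhood of
$\hat p$ in $(\widehat M,\hat g)$ on which $\nabla T$ is timelike, and let
$T$ decrease to the future. In $\mathcal N$ the chronological relation $\ll$
is open, the causal relation $\le$ is closed, and chronologically related
points are joined by a unique geodesic, which is timelike
\cite[Lemma~14.2]{ONeill}.

Any two piecewise smooth future timelike curves in $\mathcal N$ with the
same endpoints are homotopic through such curves. To see this, replace a
growing initial portion of each curve by the geodesic with the same
endpoints.

Write $\hat c=G\circ c_z$ and $\hat c'=G\circ c_{z'}$. Take $r$ so small
that both curves lie in $\mathcal N$ on $(0,r]$. Then
$\hat c(r)\ll\hat c(r/2)\le\hat p$, so $\hat c(r)\ll\hat p$. In the same
way, $\hat c'(r')\ll\hat p$ for all $r'\in(0,r]$. By openness we can choose
first $r'<r$ and then $\rho<r$ such that
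\[
 \hat c(r)\ll\hat c'(r')\ll\hat c(\rho).
\]
Hence there is a timelike homotopy in $\mathcal N$, with fixed endpoints,
from $\hat c|_{[\rho,r]}$ to a curve through $\hat c'(r')$.

All curves of this homotopy end in the open set
$\mathcal O=\{U,V>0,\ |\theta-\Theta(z)|<t\}$, on which $\hat g=g$. Along a
past directed causal curve in $\mathcal O$, neither $t$ nor
$t-|\theta-\Theta(z)|$ decreases. So the whole homotopy lies in
$\mathcal O$, which is part of the universal cover of $M$. Its projection
is a timelike homotopy in $M$, with fixed endpoints, from
$c_z|_{[\rho,r]}$ to a curve through $c_{z'}(r')$.

The set of parameters for which the projected curve lies in the chart $\cU$
is nonempty and open. By \eqref{eq:confine}, it is also the set of
parameters for which the curve lies in the compact ball $|q-p_z|\le3r$, so
it is closed. Therefore $c_{z'}(r')$ lies in this ball, and $|z'-z|\le3r$.
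Letting $r\to0$ gives $z=z'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The sets
\[
 \Omega_1=\{c_z(r):z\in\inte B,\ 0\le r<r_0\},\qquad
 \mathcal Q=\{(U,V,\theta,\bar x):U,V\ge0\}
\]
are topological four-manifolds with boundary. The map
$G:\Omega_1\to\mathcal Q$ is continuous and injective, and it sends interior
to interior and boundary to boundary. It therefore induces a continuous
injection between their doubles. By invariance of domain, $G$ is a
homeomorphism of $\Omega_1$ onto a relatively open subset of $\mathcal Q$.

This subset lies in $\cK_J$, and the points of $\cK_J$ with $UV=0$ have
$\theta\in J$. Hence $\Theta(0)\in\inte J\subset\inte Z$. Since $\gamma$
converges to $p$ within $\Omega_1$, this proves (a).

Now let the orbits be compact, and suppose that $U=V=0$ at $G(p)$. Then for
some $\varepsilon>0$ and all small $t$, the lift of $\Omega$ contains the
rectangle
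\[
 \theta=\Theta(0),\qquad|\bar x-\bar x(p)|<\varepsilon,\qquad
 |\bar y|<\log(\varepsilon/t)
\]
at time $t$. Its coordinate area tends to infinity as $t\to0$, so for small
$t$ it cannot project injectively to an orbit torus. This is a
contradiction, because the lift of $\Omega$ projects injectively to $M$.

Thus $U>0$ or $V>0$ at $G(p)$. In the first case $(s,y^+)=(UV,\log U)$ can
replace $(U,V)$ as coordinates near $G(p)$. In the second case
$(s,y^-)=(UV,-\log V)$ can. Composing $G$ with this coordinate change and
with the quotient map by $\Lambda$, and shrinking the neighborhood of $p$,
we obtain (b).
\end{proof}

\section{Transverse collapse and an averaged initial-data criterion}
\label{sec:criteria}

Take $\Lambda=(2\pi\mathbb Z)^3$ and put
$L(\tau)=\int_{S^1}A(\tau,\theta)\,d\theta$. Let $X_\tau$ be the leaf at time
$\tau$ with its induced distance and normalized volume. By
\cite[Lemma~3.1]{CU}, its observable distance from the one-point space
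satisfies $d_{\rm conc}(X_\tau,*)\ge L(\tau)/(4+L(\tau))$.

\begin{cor}[Collapse along a sequence of leaves]\label{cor:collapse}
If $\liminf_{\tau\to\infty}L(\tau)=0$, then $(M,g)$ is $C^0$-inextendible.
This applies in particular if
$\liminf_{\tau\to\infty}d_{\rm conc}(X_\tau,*)=0$.
\end{cor}
\begin{proof}
If there is a $C^0$-extension, $Z$ contains a compact interval $J$ of
positive length. By Theorem~\ref{thm:critical}, $\log A$ is bounded for
$\tau\ge0$ and $\theta\in J$. So $L(\tau)$ stays away from zero.
\end{proof}

For the criterion on Cauchy data, set $w_\pm(\nu)=(1\pm\nu)/\sqrt{1-\nu^2}$
and
\[
 \mathcal M_\tau(\psi)=\frac1{2\pi}\sum_\pm\int_{-1}^1
 w_\pm(\nu)\,|Y_\pm|(\tau,\psi+\nu e^{-\tau})\,d\nu.
\]
The weights have total integral $2\pi$. Thus $\mathcal M_\tau(\psi)$ is an
average of the characteristic speeds on a single leaf.

\begin{cor}[Averaged characteristic criterion]\label{cor:data}
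One has $v_\infty\le\mathcal M_{\tau_0}$ for every $\tau_0$. If
$\mathcal M_{\tau_0}<1$ on a dense subset of $S^1$, then $(M,g)$ is
$C^0$-inextendible.
\end{cor}
\begin{proof}
In the variables $\tau$ and $\nu=e^\tau(\theta-\psi)$, the locally Lipschitz
functions $F_\pm=|Y_\pm|$ satisfy, by \eqref{eq:char},
\[
 \partial_\tau F_\pm+(\nu\mp1)\partial_\nu F_\pm\le\tfrac12(F_\mp-F_\pm)
\]
almost everywhere. The function $(\nu\mp1)w_\pm=\mp\sqrt{1-\nu^2}$ vanishes
at both ends of $[-1,1]$ and has derivative $\frac12(w_\pm-w_\mp)$.
Multiplying by $w_\pm$, integrating by parts and adding, we find that
$\mathcal M_\tau(\psi)$ is nonincreasing in $\tau$. Its limit is
$v_\infty(\psi)$ by Theorem~\ref{thm:velocity}. The last assertion follows
from Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}[Sharpness]
The condition $\max_\pm\sup_\theta|Y_\pm|(\tau_0,\theta)<1$ used in
\cite{CU} implies that of Corollary~\ref{cor:data}. The strict inequality in
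the corollary cannot be dropped. The flat solution $P=\tau$, $Q=0$ has
$\mathcal M_\tau\equiv1$ and $Z=S^1$, and it is smoothly extendible.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CU} S.~L. Cacciatori and P.~Ursino, \emph{Metric-measure
concentration and strong cosmic censorship in vacuum Gowdy spacetimes},
arXiv:2308.00080.

\bibitem{CS} P.~Cameron and J.~Sbierski, \emph{On the uniqueness of
continuous spacetime extensions in $1+1$ dimensions with applications to
weak null singularities}, arXiv:2511.13422.

\bibitem{CC} M.~Chae and P.~T. Chru\'sciel, \emph{On the dynamics of Gowdy
space-times}, Comm. Pure Appl. Math. \textbf{57} (2004), 1015--1074.

\bibitem{CK} P.~T. Chru\'sciel and P.~Klinger, \emph{The annoying null
boundaries}, arXiv:1801.06037.

\bibitem{CL} P.~T. Chru\'sciel and K.~Lake, \emph{Cauchy horizons in Gowdy
spacetimes}, Class. Quantum Grav. \textbf{21} (2004), S153--S169;
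arXiv:gr-qc/0307088.

\bibitem{GL} G.~J. Galloway and E.~Ling, \emph{Some remarks on the
$C^0$-(in)extendibility of spacetimes}, Ann. Henri Poincar\'e \textbf{18}
(2017), 3427--3447.

\bibitem{GLS} G.~J. Galloway, E.~Ling and J.~Sbierski, \emph{Timelike
completeness as an obstruction to $C^0$-extensions}, Comm. Math. Phys.
\textbf{359} (2018), 937--949; arXiv:1704.00353.

\bibitem{Gunara} B.~E. Gunara, \emph{Longitudinal expansion and
$C^0$-inextendibility of Lorentzian spacetimes}, arXiv:2607.14741.

\bibitem{Le} P.~Le, \emph{Volume-distance-ratio asymptote and spacetime
inextendibility}, preprint, 2025.

\bibitem{Miethke} B.~Miethke, \emph{$C^0$-inextendibility of the Kasner
spacetime}, arXiv:2408.05257.

\bibitem{Moncrief} V.~Moncrief, \emph{Global properties of Gowdy spacetimes
with $T^3\times\mathbb R$ topology}, Ann. Physics \textbf{132} (1981),
87--107.

\bibitem{ONeill} B.~O'Neill, \emph{Semi-Riemannian Geometry with
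Applications to Relativity}, Academic Press, 1983.

\bibitem{RaczWald} I.~R\'acz and R.~M. Wald, \emph{Extensions of spacetimes
with Killing horizons}, Class. Quantum Grav. \textbf{9} (1992), 2643--2656.

\bibitem{RW01} A.~D. Rendall and M.~Weaver, \emph{Manufacture of Gowdy
spacetimes with spikes}, Class. Quantum Grav. \textbf{18} (2001),
2959--2975.

\bibitem{R04} H.~Ringstr\"om, \emph{On a wave map equation arising in
general relativity}, Comm. Pure Appl. Math. \textbf{57} (2004), 657--703;
arXiv:gr-qc/0303062.

\bibitem{R05} H.~Ringstr\"om, \emph{Curvature blow up on a dense subset of
the singularity in $T^3$-Gowdy}, J. Hyperbolic Differ. Equ. \textbf{2}
(2005), 547--564.

\bibitem{R06} H.~Ringstr\"om, \emph{Existence of an asymptotic velocity and
implications for the asymptotic behavior in the direction of the
singularity in $T^3$-Gowdy}, Comm. Pure Appl. Math. \textbf{59} (2006),
977--1041.

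\bibitem{R09} H.~Ringstr\"om, \emph{Strong cosmic censorship in $T^3$-Gowdy
spacetimes}, Ann. of Math. (2) \textbf{170} (2009), 1181--1240.

\bibitem{R10} H.~Ringstr\"om, \emph{Cosmic censorship for Gowdy spacetimes},
Living Rev. Relativ. \textbf{13} (2010), 2.

\bibitem{Sb18} J.~Sbierski, \emph{The $C^0$-inextendibility of the
Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry},
J. Differential Geom. \textbf{108} (2018), 319--378.

\bibitem{SbNote} J.~Sbierski, \emph{On the proof of the
$C^0$-inextendibility of the Schwarzschild spacetime}, J. Phys. Conf. Ser.
\textbf{968} (2018), 012012; arXiv:1711.11380.

\bibitem{SbUnique} J.~Sbierski, \emph{Uniqueness and non-uniqueness results
for spacetime extensions}, arXiv:2208.07752.

\bibitem{Whitney} H.~Whitney, \emph{Analytic extensions of differentiable
functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36}
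(1934), 63--89.

\end{thebibliography}

\end{document}
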